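\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{No Lavrentiev gap for membranes in finite elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

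\begin{document}

\begin{abstract}
We prove that smooth maps are dense in energy in $W^{1,2}$ for frame-indifferent energies of surfaces, and that for such energies quasiconvexity implies weak lower semicontinuity. No upper bound on the integrand is assumed. It follows that the membrane model of Le Dret and Raoult is the $\Gamma$-limit of three-dimensional elasticity without cracks for every continuous, frame-indifferent stored energy with quadratic coercivity, under either of the constraints $\det\nabla u>0$ and $\det \nabla u=1$. This covers Mooney--Rivlin rubber, and the exponent two is optimal. The main tool holds in all dimensions: a Lipschitz $n$-surface of area $V$ in $\R^m$ can be collapsed to zero area by a $1$-Lipschitz map of $\R^m$ that moves no point by more than $CV^{1/n}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the variational theory of elastic membranes whose stored energy obeys no bound from above. The nonlinear membrane model was obtained as a $\Gamma$-limit of three-dimensional elasticity by Le Dret and Raoult~\cite{LDR}, after the work~\cite{ABP} on strings. It was extended to orientation-preserving deformations by Ben Belgacem~\cite{BB} and by Anza Hafsa and Mandallena~\cite{AHM}, and to incompressible ones by Trabelsi~\cite{Tra} and by Conti and Dolzmann~\cite{CD}. Almi, Reggiani and Solombrino~\cite{ARS} added brittle fracture. Cohesive surface energies are treated in~\cite{MR}, and a formulation with Young measures is given in~\cite{NPP}.

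Let $\Sigma\subset\R^2$ be a bounded open set with Lipschitz boundary. A film of thickness $\rho$ occupies $\Sigma_\rho:=\Sigma\times(-\frac\rho2,\frac\rho2)$, and a deformation $v$ has energy $\int_{\Sigma_\rho}W(\nabla v)\,dy$. Let $\mathcal D$ be one of the sets
\[
\{F\in\M^{3\times3}:\det F>0\},\qquad \{F\in\M^{3\times3}:\det F=1\}.
\]
Our only assumptions on $W\colon\M^{3\times3}\to[0,+\infty]$ are:
\begin{itemize}
\item[($H_1$)] $W$ is finite and continuous on $\mathcal D$, and $W=+\infty$ outside $\mathcal D$;
\item[($H_2$)] $W(RF)=W(F)$ for all $F$ and all $R\in SO(3)$;
\item[($H_3$)] $W(F)\ge c|F|^2-1/c$ for some $c>0$ and all $F$.
\end{itemize}
In terms of $u(x):=v(x_1,x_2,\rho x_3)$, the energy per unit thickness is
\begin{equation}\label{Irho}
\mathcal I_\rho(u):=
\begin{cases}
\displaystyle\int_{\Sigma_1}W\Big(\nabla_\alpha u\,\Big|\,\frac1\rho\partial_3u\Big)\,dx&\text{if }u\in W^{1,2}(\Sigma_1,\R^3),\\[1mm]
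+\infty&\text{otherwise in }L^2(\Sigma_1,\R^3),
\end{cases}
\end{equation}
where $\nabla_\alpha u:=(\partial_1u|\partial_2u)$. The expected limit is
\begin{equation}\label{I0}
\mathcal I_0(u):=
\begin{cases}
\displaystyle\int_\Sigma \Q W_0(\nabla_\alpha u)\,dx&\text{if }u\in W^{1,2}(\Sigma_1,\R^3)\text{ and }\partial_3u=0,\\[1mm]
+\infty&\text{otherwise in }L^2(\Sigma_1,\R^3).
\end{cases}
\end{equation}
Here $\Q$ denotes the quasiconvex envelope, and $W_0(A):=\inf_{\xi\in\R^3}W(A|\xi)$ for $A\in\M^{3\times2}$.

The derivations in~\cite{AHM,CD,ARS} use a further hypothesis: for one and the same exponent $p$,
\begin{equation}\label{growth}
c|F|^p-\tfrac1c\le W(F)\le c_\delta(1+|F|^p)\qquad\text{for }F\in\mathcal D,\ \det F\ge\delta .
\end{equation}
Weakening it is one of the problems proposed in~\cite{ARS}, and the problem is already present for films that do not break. Condition \eqref{growth} excludes the Mooney--Rivlin model for rubber,
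\begin{equation}\label{MR}
W(F)=a_1|F|^2+a_2|\cof F|^2\quad\text{for }\det F=1,\qquad a_1,a_2>0,
\end{equation}
which grows quadratically in uniaxial stretch and quartically in biaxial stretch. It also excludes the exponential and fibre-reinforced laws used for soft tissue.

Without \eqref{growth} one meets two general obstacles. First, quasiconvexity is not known to imply weak lower semicontinuity; see~\cite{BM,Ball} and the recent account in~\cite{AFGKK}. Second, recovery sequences are built from smooth surfaces, so one must know that smooth maps are dense in energy. This is what we mean by the absence of a Lavrentiev gap. The available general results require the integrand to be comparable to a convex function~\cite{AHM2,DG}, or require its upper exponent $q$ to be close to its lower exponent $p$~\cite{Mar,FM}. In the plane the condition of~\cite{FM} is $q<2p$, whereas \eqref{MR} has $q=2p$. Nor can the second obstacle be bypassed through a brittle model. Cracks of vanishing area cost nothing in the limit, so an upper bound in $GSBV$ does not produce continuous deformations.

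We show that frame indifference removes both obstacles. Let $f\colon\M^{m\times2}\to[0,+\infty)$ be quasiconvex and depend only on $A^TA$. With no growth condition on $f$, we prove that
\begin{itemize}
\item smooth maps are dense in $W^{1,2}$ with convergence of $\int f(\nabla u)\,dx$ (Theorem~\ref{t:density});
\item $\int f(\nabla u)\,dx$ is sequentially weakly lower semicontinuous in $W^{1,2}$ (Theorem~\ref{t:lsc}).
\end{itemize}
From these facts we deduce that $\mathcal I_\rho$ $\Gamma$-converges to $\mathcal I_0$ under ($H_1$)--($H_3$) alone, with smooth recovery sequences (Theorem~\ref{t:main}). For \eqref{MR} the limit is Pipkin's tension-field energy~\cite{Pip1} (Corollary~\ref{c:MR}). Smooth immersions are dense in energy also for densities that have no convexity property and blow up when area is compressed to zero (Corollary~\ref{c:imm}). Nonconvex pointwise constraints on the gradient can be preserved up to an arbitrarily small error (Corollary~\ref{c:constraint}). The exponent $2$ in ($H_3$) cannot be lowered (Proposition~\ref{p:sharp}).

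The proofs rest on one idea. Mollifications and cut-offs create a small set $E$ on which $f$ of the gradient is out of control. Instead of estimating $f$ there, we compose the whole map with a $1$-Lipschitz map $\Psi$ of the ambient space which crushes the image of $E$ to zero area. By frame indifference, this composition increases the energy density nowhere. On $E$ the new gradient has rank at most one, and on such matrices $f$ agrees with a convex function below $f$, which behaves well under mollifications and cut-offs. The Lipschitz constant of $\Psi$ is essential, since $f(2A)$ need not be controlled by $f(A)$.

The existence of such a $\Psi$ close to the identity is Theorem~\ref{t:collapse}. Deformations of a set of small $n$-volume $V$ onto a set of lower dimension, at scale $V^{1/n}$, go back to Federer and Fleming~\cite{FF}; see also~\cite{Guth}. Those deformations are not contractions. Lipschitz perturbations adapted to null or purely unrectifiable sets appear in the work of Alberti, Cs\"ornyei and Preiss~\cite{ACP} and of Bate~\cite{Bate}. We obtain $\Psi$ by repeated gradient steps along convex functions given by optimal transport. The inequality behind each step is the one used in the transport proof of the isoperimetric inequality~\cite{Vil} and in Serre's compensated integrability~\cite{Serre}.

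The remaining ingredients are known. The monotonicity of relaxed membrane energies is due to Pipkin~\cite{Pip1,Pip2}. Multiplying by a factor $t<1$ to absorb errors is standard for convex growth~\cite{AHM2,DG}. The Nash--Kuiper theorem was used for recovery sequences by Conti and Maggi~\cite{CM}, and the correction of the determinant comes from~\cite{CD}. As in~\cite{ARS}, we impose neither lateral boundary conditions nor global injectivity.

\section{Notations and Preliminaries}

\subsection{Notations}
We write $|E|$ for the Lebesgue measure of $E\subset\R^n$, $B_r(x)$ for open balls, $B_r:=B_r(0)$ and $\omega_n:=|B_1|$. For $A\in\M^{m\times n}$ with $n\le m$, the Euclidean norm is $|A|$, the operator norm is $\|A\|$, and
\[
J(A):=\sqrt{\det (A^TA)}\le|A|^n .
\]
By the Cauchy--Binet formula, $J(A)$ is the Euclidean norm of the vector of $n\times n$ minors of $A$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

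We write $B\preceq A$ if $|B\xi|\le|A\xi|$ for all $\xi\in\R^n$. Equivalently, $B=MA$ for some $M\in\M^{m\times m}$ with $\|M\|\le1$. In this case $|B|\le|A|$ and $J(B)\le J(A)$. If $\Psi\colon\R^m\to\R^m$ is $1$-Lipschitz and $w$ is a Sobolev map, then
\begin{equation}\label{chain}
\nabla(\Psi\circ w)\preceq\nabla w\quad\text{a.e.},
\end{equation}
as one sees by comparing difference quotients in a countable dense set of directions.

\begin{defn}
A locally bounded Borel function $f\colon\M^{m\times2}\to\R$ is \emph{quasiconvex} if $|U|f(A)\le\int_Uf(A+\nabla\phi)\,dx$ for all $A$, all bounded open sets $U$ and all $\phi\in W_0^{1,\infty}(U,\R^m)$. For $h\colon\M^{m\times2}\to[0,+\infty]$, the envelope $\Q h$ is the supremum of the quasiconvex functions below $h$.
\end{defn}

Quasiconvex functions are rank-one convex, and finite rank-one convex functions are continuous~\cite[Theorem 5.3]{Dac}. If $h\ge0$ is Borel and locally bounded, then $\Q h$ is quasiconvex, and by~\cite[Theorem 6.9]{Dac}
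\begin{equation}\label{dac}
\Q h(A)=\inf\Big\{\int_{(0,1)^2}h(A+\nabla\phi)\,dx:\ \phi\in W^{1,\infty}_0((0,1)^2,\R^m)\Big\}.
\end{equation}

\subsection{Invariant Integrands}
We call a function $f$ on $\M^{m\times2}$ \emph{invariant} if $f(RA)=f(A)$ for all $R\in O(m)$. For $m=3$ it is enough to check this for $R\in SO(3)$, because every $A\in\M^{3\times2}$ is fixed by a reflection of $\R^3$.

\begin{lem}\label{l:inv}
Let $f\colon\M^{m\times2}\to\R\cup\{+\infty\}$ be invariant and rank-one convex, and set
\begin{equation}\label{phi}
\varphi(A):=\sup\{f(e_1\otimes A^Te):\ e\in\R^m,\ |e|\le1\}.
\end{equation}
Then:
\begin{enumerate}
\item[\textnormal{(i)}] if $B\preceq A$, then $f(B)\le f(A)$ and $\varphi(B)\le\varphi(A)$;
\item[\textnormal{(ii)}] $\varphi$ is convex and $\varphi\le f$;
\item[\textnormal{(iii)}] $f(B)=\varphi(B)$ if $\rank B\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
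Let $B=MA$, where $M=R_1\diag(d)R_2$ with $R_i\in O(m)$ and $d\in[0,1]^m$. The function $s\mapsto f(\diag(s)R_2A)$ is convex in each $s_i$, since $s_i$ affects only one row. It equals $f(A)$ on $\{-1,1\}^m$, so it is at most $f(A)$ on $[-1,1]^m$. Hence $f(B)\le f(A)$. The inequality for $\varphi$ follows from $B^Te=A^T(M^Te)$.

Any two matrices of the form $e_1\otimes\xi$ differ by a matrix of rank at most one. Thus $\xi\mapsto f(e_1\otimes\xi)$ is convex, and so is $\varphi$. Since $e_1\otimes A^Te\preceq A$, we have $\varphi\le f$. Finally, if $B=b\otimes\xi$ with $|b|=1$, then $f(B)=f(e_1\otimes B^Tb)\le\varphi(B)$.
\end{proof}

\subsection{Convex Potentials and Short Maps}
We use the theorem of Brenier and McCann in the following form~\cite[Theorems 2.12 and 4.8]{Vil}. Let $U\subset\R^n$ be bounded and open, with $|U|=|B_r|$. Then there is a convex function $h\colon\R^n\to\R\cup\{+\infty\}$, finite in $U$, whose gradient pushes Lebesgue measure on $U$ forward to Lebesgue measure on $B_r$. Its pointwise Hessian has determinant $1$ a.e.\ in $U$.

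\begin{lem}\label{l:pot}
Let $S\subset\R^n$ be compact, with $|S|<\omega_nr^n$. There is a convex function $h\in C^\infty(\R^n)$ with bounded Hessian such that $|\nabla h|\le r$ in $\R^n$ and $\Delta h\ge n$ on $S$.
\end{lem}

\begin{proof}
Choose a bounded open set $U\supset S$ with $|U|=|B_r|$, and let $h$ be as above. Replace $h$ by the supremum of its tangent planes at those points of $U$ where it is differentiable with gradient in $B_r$. This does not change $h$ in $U$, and makes it finite and $r$-Lipschitz on $\R^n$. The distributional Hessian of a convex function dominates the pointwise one. By the inequality of arithmetic and geometric means, $\Delta h\ge n$ in $U$ in the sense of distributions. Now mollify $h$ at a scale smaller than the distance from $S$ to $\R^n\setminus U$.
\end{proof}

Let $\DD\subset\R^2$ be a closed disc, and let $g$ be a smooth field of positive definite matrices on $\DD$. The theorem of Nash and Kuiper~\cite{Nash,Kui} states that every smooth immersion $w\colon\DD\to\R^3$ with $\nabla w^T\nabla w<g$ is a uniform limit of $C^1$ maps $y$ with $\nabla y^T\nabla y=g$. We need the following known variant (cf.~\cite{Gro}), whose reduction to that statement is given in the Appendix.

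\begin{lem}\label{l:NK}
Let $w\in C^\infty(\DD,\R^3)$ satisfy $\nabla w^T\nabla w<g$. There are immersions $y_j\in C^\infty(\DD,\R^3)$ such that $y_j\to w$ and $\nabla y_j^T\nabla y_j\to g$ uniformly.
\end{lem}

\section{Approximation Results without Growth Conditions}

\subsection{Density in Energy}
Our first goal is the following theorem. Throughout this section $m\ge2$ whenever the domain is planar.

\begin{thm}\label{t:density}
Let $f\colon\M^{m\times2}\to[0,+\infty)$ be invariant and rank-one convex. For every $u\in W^{1,2}(\Sigma,\R^m)$ there are $u_j\in C^\infty(\R^2,\R^m)$ such that
\[
u_j\to u\ \text{ in }W^{1,2}(\Sigma,\R^m),\qquad\int_\Sigma f(\nabla u_j)\,dx\to\int_\Sigma f(\nabla u)\,dx .
\]
\end{thm}

The proof depends on a geometric statement which holds in every dimension.

\begin{thm}\label{t:collapse}
Let $1\le n\le m$ and $\kappa:=2\binom mn(2/\omega_n)^{1/n}$. Let $w\colon\R^n\to\R^m$ be Lipschitz, let $E\subset\R^n$ be compact, and put $V:=\int_EJ(\nabla w)\,dx$. For every $\theta\ge0$ there is a $1$-Lipschitz map $\Psi\colon\R^m\to\R^m$, smooth if $\theta>0$, such that
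\[
\|\Psi-\Id\|_{L^\infty}\le\kappa V^{1/n},\qquad J(\nabla(\Psi\circ w))\le\theta^nJ(\nabla w)\quad\text{a.e.\ in }E .
\]
\end{thm}

\begin{proof}
If $V=0$ take $\Psi=\Id$. Otherwise, let $\Theta$ be the set of $\theta\in(0,1]$ for which some smooth $1$-Lipschitz $\Psi$ satisfies
\begin{equation}\label{adm}
\|\Psi-\Id\|_{L^\infty}\le\kappa(1-\theta)V^{1/n},\qquad J(\nabla(\Psi\circ w))\le\theta^nJ(\nabla w)\quad\text{a.e.\ in }E .
\end{equation}
Then $1\in\Theta$. Let $\theta_*:=\inf\Theta$, and choose $\theta_k\in\Theta$ with $\theta_k\to\theta_*$ and corresponding maps $\Psi_k$. Along a subsequence, $\Psi_k$ converges locally uniformly to a $1$-Lipschitz map $\Psi_*$ with $\|\Psi_*-\Id\|_{L^\infty}\le\kappa V^{1/n}$. The maps $\Psi_k\circ w$ are equi-Lipschitz, so the minors of their gradients converge weakly$^*$ in $L^\infty$. Hence
\begin{equation}\label{limarea}
\int_EJ(\nabla(\Psi_*\circ w))\,dx\le\theta_*^nV .
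\end{equation}
If $\theta_*=0$, the maps $\Psi_k$ prove the theorem for $\theta>0$, and $\Psi_*$ proves it for $\theta=0$. We assume $\theta_*>0$ and derive a contradiction.

\smallskip
\noindent\textbf{Step 1:} We construct a convex function on $\R^m$. Let $P_i\colon\R^m\to\R^n$, $1\le i\le\binom mn$, be the coordinate projections. By \eqref{limarea} and the area formula, each compact set $P_i\Psi_*(w(E))$ has measure at most $\theta_*^nV$. It therefore has a compact neighbourhood $S_i$ with $|S_i|<2\theta_*^nV$. Apply Lemma~\ref{l:pot} to $S_i$ with $r=\theta_*(2V/\omega_n)^{1/n}$, and call the resulting function $h_i$. Then
\[
G(y):=\sum_ih_i(P_iy)
\]
is smooth and convex, has bounded Hessian, and satisfies $|\nabla G|\le\frac\kappa2\theta_*V^{1/n}$.

Let $N:=\bigcap_iP_i^{-1}(S_i)$, which is a neighbourhood of $\Psi_*(w(E))$. We claim that
\begin{equation}\label{trace}
\tr\big(O^T\nabla^2G(y)\,O\big)\ge n\qquad\text{for all }y\in N\text{ and }O\in\M^{m\times n}\text{ with }O^TO=I .
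\end{equation}
Indeed, the singular values of $L_i:=P_iO$ are at most $1$, so $L_iL_i^T\ge(\det L_i)^2I$. Moreover $\sum_i(\det L_i)^2=1$ by the Cauchy--Binet formula. Since $\nabla^2h_i\ge0$,
\[
\tr\big(O^T\nabla^2G(y)\,O\big)=\sum_i\tr\big(\nabla^2h_i(P_iy)L_iL_i^T\big)\ge\sum_i(\det L_i)^2\Delta h_i(P_iy)\ge n .
\]

\noindent\textbf{Step 2:} We take one gradient step. Fix $t\in(0,1)$ with $t\nabla^2G\le I$ on $\R^m$, and let $\Phi:=\Id-t\nabla G$. The matrix $M:=\nabla\Phi(y)$ is symmetric and $0\le M\le I$. So $\Phi$ is $1$-Lipschitz, and $M^2\le M$. Write any $A\in\M^{m\times n}$ as $A=O\sqrt{A^TA}$ with $O^TO=I$. For $y\in N$, the inequality of arithmetic and geometric means and \eqref{trace} give
\[
J(MA)^2=\det(O^TM^2O)\,J(A)^2\le\Big(\frac1n\tr(O^TMO)\Big)^nJ(A)^2\le(1-t)^nJ(A)^2 .
\]
In particular $J(MA)\le(1-t/2)^nJ(A)$.

For large $k$ we have $\Psi_k(w(E))\subset N$. Hence the smooth $1$-Lipschitz map $\Phi\circ\Psi_k$ satisfies the second inequality in \eqref{adm} with $\theta_k':=(1-t/2)\theta_k$. It also satisfies the first, because $\theta_*\le\theta_k$ and so
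\[
\|\Phi\circ\Psi_k-\Id\|_{L^\infty}\le\kappa(1-\theta_k)V^{1/n}+\frac{t\kappa}2\theta_kV^{1/n}=\kappa(1-\theta_k')V^{1/n}.
\]
Thus $\theta_k'\in\Theta$. But $\theta_k'\to(1-t/2)\theta_*<\theta_*$, a contradiction.
\end{proof}

We shall use Theorem~\ref{t:collapse} mainly in the following form.

\begin{lem}\label{l:key}
Let $f$ be as in Theorem~\ref{t:density} and $\varphi$ as in \eqref{phi}. Let $w\colon\R^2\to\R^m$ be Lipschitz and let $E\subset\R^2$ be compact. There is a Lipschitz map $v\colon\R^2\to\R^m$ such that
\[
\|v-w\|_{L^\infty}\le\kappa\|\nabla w\|_{L^2(E)},\qquad\nabla v\preceq\nabla w\ \text{ a.e.},\qquad f(\nabla v)\le\varphi(\nabla w)\ \text{ a.e.\ in }E .
\]
\end{lem}

\begin{proof}
Take $v:=\Psi\circ w$, with $\Psi$ given by Theorem~\ref{t:collapse} for $n=2$ and $\theta=0$. Then $\rank\nabla v\le1$ a.e.\ in $E$. The claims follow from \eqref{chain} and Lemma~\ref{l:inv}.
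\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
By Fatou's lemma, the energy is lower semicontinuous along strongly convergent sequences. So we may assume $f(\nabla u)\in L^1(\Sigma)$. It is enough to find, for each $\eps>0$, a Lipschitz map $v\colon\R^2\to\R^m$ with
\begin{equation}\label{goal}
\|v-u\|_{L^2(\Sigma)}\le\eps,\quad\|\nabla v\|_{L^2(\Sigma)}\le\|\nabla u\|_{L^2(\Sigma)}+\eps,\quad\int_\Sigma f(\nabla v)\,dx\le\int_\Sigma f(\nabla u)\,dx+\eps .
\end{equation}
Indeed, the first two inequalities force strong convergence in $W^{1,2}$ as $\eps\to0$. A Lipschitz map can then be mollified, and its energy converges by dominated convergence. We may also assume that $u$ is bounded. To see this, compose $u$ with the projection onto a large ball and use \eqref{chain} and Lemma~\ref{l:inv}(i).

\smallskip
\noindent\textbf{Step 1:} Fix $t\in(0,1)$. We construct $w_s\in C_c^\infty(\R^2,\R^m)$ such that $w_s\to tu$ in $W^{1,2}(\Sigma,\R^m)$ as $s\to0$, and $\varphi(\nabla w_s)$ is equi-integrable on $\Sigma$.

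Since $\Sigma$ is Lipschitz, there are finitely many bounded open sets $U_i$ covering $\overline\Sigma$, vectors $\tau_i$ and a number $\beta>0$ such that $B_{\beta s}(x+s\tau_i)\subset\Sigma$ for all $x\in U_i\cap\Sigma$ and all small $s>0$. Let $\eta_i\in C^\infty_c(U_i)$ be a partition of unity on $\overline\Sigma$. For a function $h$ on $\Sigma$, extended by zero, let $h_{i,s}(x)$ be the value at $x+s\tau_i$ of its mollification at scale $\beta s$. Set $w_s:=t\sum_i\eta_iu_{i,s}$. In $\Sigma$ we have
\begin{equation}\label{ws}
\nabla w_s=t\sum_i\eta_i(\nabla u)_{i,s}+tR_s,\qquad R_s:=\sum_i(u_{i,s}-u)\otimes\nabla\eta_i .
\end{equation}
The remainder $R_s$ is bounded in $L^\infty(\Sigma)$ and tends to zero in $L^2(\Sigma)$. Hence $w_s\to tu$ in $W^{1,2}$. By convexity and Jensen's inequality,
\[
0\le\varphi(\nabla w_s)\le t\sum_i\eta_i\big(\varphi(\nabla u)\big)_{i,s}+(1-t)\,\varphi\Big(\frac t{1-t}R_s\Big).
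\]
The first term is equi-integrable, because $\varphi(\nabla u)\le f(\nabla u)\in L^1(\Sigma)$. The second is uniformly bounded.

\smallskip
\noindent\textbf{Step 2:} Let $s$ run through a sequence tending to zero. For $\Lambda>0$ consider the compact sets
\[
E_s:=\{x\in\overline\Sigma:|\nabla w_s(x)|\ge\Lambda\}.
\]
We have $|E_s|\le C\Lambda^{-2}$, so equi-integrability gives
\[
\delta(\Lambda):=\sup_s\int_{E_s}\big(|\nabla w_s|^2+\varphi(\nabla w_s)\big)\,dx\to0\qquad\text{as }\Lambda\to\infty .
\]
Let $v_s$ be given by Lemma~\ref{l:key} for $w_s$ and $E_s$. Then $\|v_s-w_s\|_{L^\infty}\le\kappa\sqrt{\delta(\Lambda)}$ and $|\nabla v_s|\le|\nabla w_s|$. The function $f_\Lambda:=\min\{f,\max_{|A|\le\Lambda}f(A)\}$ is bounded and continuous. In $\Sigma\setminus E_s$ we have $f(\nabla v_s)\le f(\nabla w_s)=f_\Lambda(\nabla w_s)$. Therefore
\[
\limsup_{s\to0}\int_\Sigma f(\nabla v_s)\,dx\le\delta(\Lambda)+\int_\Sigma f_\Lambda(t\nabla u)\,dx\le\delta(\Lambda)+\int_\Sigma f(\nabla u)\,dx .
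\]
We obtain \eqref{goal} by choosing first $t$ close to $1$, then $\Lambda$ large, and then $s$ small.
\end{proof}

The next two corollaries are not needed for the dimension reduction. The first applies, for example, to the nonconvex constraint $\|\nabla u\|\le L$, $J(\nabla u)\le1$.

\begin{cor}\label{c:constraint}
Let $K\subset\M^{m\times2}$ be compact and invariant under left multiplication by $O(m)$. Assume that $K$ contains the segment between any two of its elements whose difference has rank one. If $u\in W^{1,\infty}(\Sigma,\R^m)$ and $\nabla u\in K$ a.e., then there are $u_j\in C^\infty(\R^2,\R^m)$ such that $u_j\to u$ and $\dist(\nabla u_j,K)\to0$ uniformly on $\Sigma$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{l:inv} to the function equal to $0$ on $K$ and to $+\infty$ elsewhere. It shows that $MK\subset K$ for $\|M\|\le1$. It also shows that $K$ contains every matrix $B$ of rank at most one such that $B\preceq A$ for some $A$ in the convex hull of $K$.

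Define $w_s$ as above, with $t=1$. Now $w_s\to u$ and $R_s\to0$ uniformly. By \eqref{ws}, the distance of $\nabla w_s$ from the convex hull of $K$ tends to zero uniformly. Fix $\eps>0$. The compact sets $E_s:=\{x\in\overline\Sigma:\dist(\nabla w_s(x),K)\ge\eps\}$ satisfy $|E_s|\to0$. Let $\Psi_s$ be given by Theorem~\ref{t:collapse} for $w_s$, $E_s$ and $\theta=s$. The maps $v_s:=\Psi_s\circ w_s$ are smooth and converge uniformly to $u$.

In $\Sigma\setminus E_s$ we have $\dist(\nabla v_s,K)\le\dist(\nabla w_s,K)<\eps$. On $E_s$, up to null sets, the values of $\nabla v_s$ can accumulate as $s\to0$ only at matrices $B$ of the kind just described. Thus, for small $s$, we have $\dist(\nabla v_s,K)\le\eps$ a.e., and by continuity everywhere, in $\Sigma$.
\end{proof}

\begin{cor}
Let $2\le n\le m$, $n\le p<\infty$ and $1\le q<\infty$, and let $\Omega\subset\R^n$ be a bounded open set with Lipschitz boundary. If $u\in W^{1,p}(\Omega,\R^m)$ and $J(\nabla u)\in L^q(\Omega)$, then there are $u_j\in C^\infty(\R^n,\R^m)$ such that $u_j\to u$ in $W^{1,p}(\Omega,\R^m)$ and the $n\times n$ minors of $\nabla u_j$ converge to those of $\nabla u$ in $L^q(\Omega)$.
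\end{cor}

\begin{proof}
Take $w_k\in C_c^\infty(\R^n,\R^m)$ converging to $u$ in $W^{1,p}(\Omega,\R^m)$. Apply Theorem~\ref{t:collapse} with $\theta=0$ to $w_k$ and $\{x\in\overline\Omega:|\nabla w_k|\ge\Lambda\}$, and let $v_k:=\Psi_k\circ w_k$. Since $|\nabla w_k|^n$ is equi-integrable on $\Omega$, we have $\sup_k\|v_k-w_k\|_{L^\infty}\to0$ as $\Lambda\to\infty$. Moreover $|\nabla v_k|\le|\nabla w_k|$ and $J(\nabla v_k)\le\min\{J(\nabla w_k),\Lambda^n\}$ a.e.\ in $\Omega$.

Mollifying and taking a diagonal sequence, we find smooth $u_j\to u$ in $L^p$ with
\[
\limsup_j\|\nabla u_j\|_{L^p}\le\|\nabla u\|_{L^p},\qquad\limsup_j\|J(\nabla u_j)\|_{L^q}\le\|J(\nabla u)\|_{L^q}.
\]
By uniform convexity, $u_j\to u$ in $W^{1,p}$. Along a subsequence the minors converge a.e., and the second bound upgrades this to convergence in $L^q$.
\end{proof}

\subsection{Lower Semicontinuity}

\begin{thm}\label{t:lsc}
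Let $f\colon\M^{m\times2}\to[0,+\infty)$ be invariant and quasiconvex. If $u_k\rightharpoonup u$ in $W^{1,2}(\Sigma,\R^m)$, then
\[
\int_\Sigma f(\nabla u)\,dx\le\liminf_{k\to\infty}\int_\Sigma f(\nabla u_k)\,dx .
\]
\end{thm}

If in addition $f(A)\ge c|A|^2-1/c$, the direct method therefore gives a minimizer in every Dirichlet class. We first treat affine limits.

\begin{lem}\label{l:affine}
Let $f$ be as in Theorem~\ref{t:lsc} and let $A\in\M^{m\times2}$. If $z_k$ is bounded in $W^{1,2}(B_1,\R^m)$ and $z_k\to Ax$ in $L^2$, then $|B_1|f(A)\le\liminf_k\int_{B_1}f(\nabla z_k)\,dx$.
\end{lem}

\begin{proof}
We may assume that the lower limit is a finite limit and, by Theorem~\ref{t:density}, that $z_k\in C^\infty(\R^2,\R^m)$. Put
\[
\zeta_k:=z_k-Ax,\qquad e_k:=|\nabla z_k|^2+f(\nabla z_k).
\]
Fix $t\in(0,1)$, $\sigma\in(0,\frac12)$ and $\delta\in(0,\frac\sigma2)$. The constants $C$ below may depend on $f$, $A$, $t$, $\sigma$ and $\sup_k\int_{B_1}e_k\,dx$, but not on $k$ or $\delta$.

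\smallskip
\noindent\textbf{Step 1:} We choose an annulus. Fubini's theorem and the Sobolev inequality on circles give
\[
\int_{1-\sigma}^{1-\sigma/2}\!\!\int_{B_{r+\delta}\setminus B_r}e_k\,dx\,dr\le C\delta,\qquad
\int_{1-\sigma}^{1-\sigma/2}\max_{\partial B_r}|\zeta_k|^2\,dr\le C\int_{B_1}\big(|\zeta_k|^2+|\zeta_k||\nabla\zeta_k|\big)\,dx .
\]
The last integral tends to zero. By Chebyshev's inequality there are $r_k\in(1-\sigma,1-\frac\sigma2)$ and $\eps_k\to0^+$ such that
\begin{equation}\label{annulus}
\int_{E_k}e_k\,dx\le C\delta,\qquad|\zeta_k|\le\eps_k\ \text{ on }\partial B_{r_k},\qquad\text{where }E_k:=\overline{B_{r_k+\delta}}\setminus B_{r_k}.
\end{equation}
From now on $k$ is so large that $\eps_k\le\delta$.

\smallskip
\noindent\textbf{Step 2:} We cut off in $E_k$. Let $\pi_k$ be the projection of $\R^m$ onto $\overline{B_{\eps_k}}$, and let $\eta(x):=(r_k+\delta-|x|)/\delta$. By \eqref{annulus}, the map
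\[
w_k:=\begin{cases}
tz_k&\text{in }B_{r_k},\\
t\,(Ax+\eta\,\pi_k\circ\zeta_k)&\text{in }E_k,\\
tAx&\text{elsewhere in }\R^2
\end{cases}
\]
is Lipschitz. By \eqref{chain}, $\nabla(\pi_k\circ\zeta_k)=M(\nabla z_k-A)$ for some $M=M(x)$ with $\|M\|\le1$. So in $E_k$ we have
\[
\nabla w_k=t\eta M\nabla z_k+tR_k,\qquad R_k:=A-\eta MA+(\pi_k\circ\zeta_k)\otimes\nabla\eta,\qquad|R_k|\le2|A|+1 .
\]
Lemma~\ref{l:inv} then yields
\[
\varphi(\nabla w_k)\le t\varphi(\nabla z_k)+(1-t)\varphi\Big(\frac t{1-t}R_k\Big)\le f(\nabla z_k)+C .
\]
Together with \eqref{annulus}, this gives
\begin{equation}\label{layer}
\int_{E_k}\big(|\nabla w_k|^2+\varphi(\nabla w_k)\big)\,dx\le C\delta .
\end{equation}

\noindent\textbf{Step 3:} We collapse the image of $E_k$. Let $v_k$ be given by Lemma~\ref{l:key} for $w_k$ and $E_k$. By \eqref{layer} and Lemma~\ref{l:inv}(i),
\[
\int_{B_1}f(\nabla v_k)\,dx\le\int_{B_1}f(\nabla z_k)\,dx+C\delta+|B_1\setminus B_{r_k}|f(tA).
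\]
Outside $B_1$ we have $|\nabla v_k|\le|A|$ and $|v_k-tAx|\le C\sqrt\delta$. Let $\chi$ be a cut-off function equal to $1$ in $B_1$ and to $0$ outside $B_{1+\sqrt\delta}$, with $|\nabla\chi|\le\delta^{-1/2}$. The Lipschitz map $tAx+\chi(v_k-tAx)$ has gradient bounded by $C$ in $B_{1+\sqrt\delta}\setminus B_1$, so its energy there is at most $C\sqrt\delta$. Testing quasiconvexity at $tA$ with this map, we find
\[
|B_{1-\sigma}|f(tA)\le|B_{r_k}|f(tA)\le\int_{B_1}f(\nabla z_k)\,dx+C\sqrt\delta .
\]
To conclude, let $k\to\infty$, then $\delta\to0$, and finally $t\to1$ and $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lsc}]
We use the blow-up method of Fonseca and M\"uller~\cite{FMu}. Passing to a subsequence, we may assume that the lower limit is a finite limit, and that $f(\nabla u_k)\,dx$ and $|\nabla u_k|^2\,dx$ converge weakly$^*$ to finite measures $\mu$ and $\nu$ on $\Sigma$.

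At a.e.\ $x_0\in\Sigma$ both measures have a finite density with respect to Lebesgue measure, and $(u(x_0+rx)-u(x_0))/r\to\nabla u(x_0)x$ in $L^2(B_1)$ as $r\to0$. Fix such a point and let $r_j\to0$. If $k_j$ grows fast enough, the maps
\[
z_j(x):=\frac{u_{k_j}(x_0+r_jx)-u(x_0)}{r_j}
\]
are bounded in $W^{1,2}(B_1,\R^m)$, converge to $\nabla u(x_0)x$ in $L^2$, and satisfy
\[
\limsup_j\int_{B_1}f(\nabla z_j)\,dx\le|B_1|\frac{d\mu}{dx}(x_0).
\]
By Lemma~\ref{l:affine}, $f(\nabla u(x_0))\le\frac{d\mu}{dx}(x_0)$. Integrating, we get
\[
\int_\Sigma f(\nabla u)\,dx\le\mu(\Sigma)\le\lim_k\int_\Sigma f(\nabla u_k)\,dx .\qedhere
\]
\end{proof}

\section{Dimension Reduction for Arbitrary Stored Energies}

\subsection{Statement of the Main Result}
Recall the functionals \eqref{Irho} and \eqref{I0}. We identify maps that do not depend on $x_3$ with maps on $\Sigma$.

\begin{thm}\label{t:main}
Let $W$ satisfy \textnormal{($H_1$)--($H_3$)}. Then $\mathcal I_\rho$ $\Gamma$-converges to $\mathcal I_0$ in $L^2(\Sigma_1,\R^3)$ as $\rho\to0$. Recovery sequences can be chosen in $C^\infty(\overline{\Sigma_1},\R^3)$.
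\end{thm}

In particular, the limit is the same for every class of admissible deformations that lies between $C^\infty(\overline{\Sigma_1},\R^3)$ and $W^{1,2}(\Sigma_1,\R^3)$.

The function $W_0$ is infinite on degenerate matrices. It is convenient to replace it by
\begin{equation}\label{What}
\widehat W(A):=\inf\{W(B|\xi):\ (B|\xi)\in\mathcal D,\ B^TB>A^TA\}.
\end{equation}

\begin{lem}\label{l:hat}
Assume \textnormal{($H_1$)} and \textnormal{($H_2$)}. Then $\widehat W$ is finite, upper semicontinuous and invariant, and $\Q W_0=\Q\widehat W$. In particular, $\Q W_0$ is finite, nonnegative, invariant and quasiconvex.
\end{lem}

\begin{proof}
The constraint in \eqref{What} can always be met, is open in $A$, and depends on $A$ only through $A^TA$. This gives the first three properties. If $(A|\xi)\in\mathcal D$ and $s>1$, then $(sA|s^{-2}\xi)$ is admissible in \eqref{What}. Letting $s\to1$, we get $\widehat W\le W_0$, hence $\Q\widehat W\le\Q W_0$.

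Conversely, let $h\le W_0$ be quasiconvex. Since $W_0$ is invariant, $h^*(A):=\max_{R\in O(3)}h(RA)$ is an invariant quasiconvex function with $h\le h^*\le W_0$. If $B^TB>A^TA$, Lemma~\ref{l:inv}(i) gives $h^*(A)\le h^*(B)\le W(B|\xi)$ for all $\xi$. Thus $h\le\widehat W$, and $\Q W_0\le\Q\widehat W$. The last assertion follows because $\widehat W$ is nonnegative, locally bounded and invariant.
\end{proof}

The lower bound is now a consequence of Theorem~\ref{t:lsc}.

\begin{prop}\label{p:liminf}
If $u_\rho\to u$ in $L^2(\Sigma_1,\R^3)$, then $\mathcal I_0(u)\le\liminf_{\rho\to0}\mathcal I_\rho(u_\rho)$.
\end{prop}

\begin{proof}
We may work along a sequence on which $\mathcal I_\rho(u_\rho)$ has a finite limit. By ($H_3$), $u_\rho$ is bounded in $W^{1,2}$ and $\partial_3u_\rho\to0$ in $L^2$. So $u\in W^{1,2}$ and $\partial_3u=0$. Along a subsequence, $u_\rho(\cdot,x_3)\to u$ in $L^2(\Sigma,\R^3)$ for a.e.\ $x_3$.

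The function $f:=\Q W_0$ satisfies $f(A)\ge c|A|^2-1/c$. Hence any sequence of slices with bounded $f$-energy is bounded in $W^{1,2}$, and Theorem~\ref{t:lsc} gives
\[
\int_\Sigma f(\nabla_\alpha u)\,dx_1dx_2\le\liminf_{\rho\to0}\int_\Sigma f(\nabla_\alpha u_\rho(\cdot,x_3))\,dx_1dx_2\qquad\text{for a.e.\ }x_3 .
\]
We conclude by Fatou's lemma, since $f(A)\le W(A|\xi)$ for all $A$ and $\xi$.
\end{proof}

\subsection{An intermediate step: smooth immersions with a director field}

\begin{prop}\label{p:imm}
Assume \textnormal{($H_1$)} and \textnormal{($H_2$)}, and let $u\in W^{1,2}(\Sigma,\R^3)$. There are $y_j,b_j\in C^\infty(\overline\Sigma,\R^3)$ such that $(\nabla y_j|b_j)\in\mathcal D$ on $\overline\Sigma$, $y_j\to u$ in $L^2(\Sigma,\R^3)$, and
\[
\limsup_{j\to\infty}\int_\Sigma W(\nabla y_j|b_j)\,dx\le\int_\Sigma\Q W_0(\nabla u)\,dx .
\]
\end{prop}

\begin{proof}
Put $f:=\Q W_0$. By Lemma~\ref{l:hat} and Theorem~\ref{t:density}, we may assume $u\in C^\infty(\R^2,\R^3)$. Fix $\eps>0$ and a closed disc $\DD$ whose interior contains $\overline\Sigma$.

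\smallskip
\noindent\textbf{Step 1:} We find $w\in C^\infty(\DD,\R^3)$ with
\begin{equation}\label{step1}
\|w-u\|_{L^\infty(\Sigma)}<\eps,\qquad\int_\Sigma\widehat W(\nabla w)\,dx<\int_\Sigma f(\nabla u)\,dx+\eps .
\end{equation}
Interpolate $u$ on a fine regular triangulation. The interpolant is close to $u$ in $W^{1,\infty}(\DD)$, and $f$ is continuous. Let $A$ be its gradient on an open triangle $T$. Cover all of $T\cap\Sigma$, except a set of small measure, by finitely many small disjoint squares contained in it. On each square add a rescaled copy of an almost optimal test function in \eqref{dac} for $\Q\widehat W(A)=f(A)$. Since $\widehat W(A)$ is finite, this yields a Lipschitz map that satisfies \eqref{step1}. Now mollify it. The gradients stay bounded and converge a.e., and $\widehat W$ is upper semicontinuous. By Fatou's lemma, \eqref{step1} is preserved.

\smallskip
\noindent\textbf{Step 2:} We select a metric and a director. Every $F=(B|\xi)\in\mathcal D$, with $B=(B^1|B^2)$, can be written with
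\begin{equation}\label{director}
\xi=Ba+d\,\frac{B^1\wedge B^2}{|B^1\wedge B^2|^2},\qquad a\in\R^2,\quad d=\det F .
\end{equation}
By ($H_2$), $W(F)=\widetilde W(g,a,d)$, where $g:=B^TB$. The function $\widetilde W$ is continuous on the convex set
\[
\mathcal P:=\{g>0\}\times\R^2\times\det(\mathcal D),
\]
in which $\det(\mathcal D)$ is $(0,\infty)$ or $\{1\}$.

The function $\widehat W(\nabla w)$ is bounded and upper semicontinuous on $\DD$. So there is a continuous function $h>\widehat W(\nabla w)$ on $\DD$ with $\int_\Sigma h\,dx<\int_\Sigma f(\nabla u)\,dx+\eps$. By \eqref{What} and compactness, $\DD$ is covered by finitely many bounded open sets $U_i$ for which there are $q_i=(g_i,a_i,d_i)\in\mathcal P$ with
\[
g_i>\nabla w^T\nabla w\quad\text{and}\quad\widetilde W(q_i)<h\qquad\text{in }U_i\cap\DD .
\]
Take $\chi_i\in C_c^\infty(U_i,[0,1])$ such that the sets $\{\chi_i=1\}$ cover $\DD$ and the measures $|U_i\setminus\{\chi_i=1\}|$ are small. Define
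\[
(g,a,d):=\sum_i\chi_i\prod_{j<i}(1-\chi_j)\,q_i .
\]
This is a convex combination, so $g>\nabla w^T\nabla w$ on $\DD$. Its values lie in the convex hull of the $q_i$, on which $\widetilde W$ is bounded. Outside a set of arbitrarily small measure, it coincides at $x$ with some $q_i$ such that $x\in U_i$. We may therefore arrange that
\begin{equation}\label{step2}
\int_\Sigma\widetilde W(g,a,d)\,dx<\int_\Sigma f(\nabla u)\,dx+\eps .
\end{equation}

\noindent\textbf{Step 3:} By Lemma~\ref{l:NK} there is a smooth immersion $y$ with $\|y-w\|_{L^\infty}<\eps$, and with $\nabla y^T\nabla y$ so close to $g$ that \eqref{step2} holds with $\nabla y^T\nabla y$ in place of $g$. Let $b$ be the vector field given by \eqref{director} with $B=\nabla y$. Then $(\nabla y|b)\in\mathcal D$ and $W(\nabla y|b)=\widetilde W(\nabla y^T\nabla y,a,d)$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

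Proposition~\ref{p:imm} also rules out a gap for membrane energies that have not been relaxed. The next statement adds convergence of the energy to the approximation by immersions of Gromov and Eliashberg~\cite{Gro}, on which~\cite{AHM,ARS} rely.

\begin{cor}\label{c:imm}
Let $f_0\colon\M^{3\times2}\to[0,+\infty]$ be continuous, invariant, and finite on matrices of rank two. Let $u\in W^{1,2}(\Sigma,\R^3)$ satisfy $f_0(\nabla u)\in L^1(\Sigma)$. There are immersions $y_j\in C^\infty(\overline\Sigma,\R^3)$ such that $y_j\to u$ in $W^{1,2}$ and $\int_\Sigma f_0(\nabla y_j)\,dx\to\int_\Sigma f_0(\nabla u)\,dx$.
\end{cor}

\begin{proof}
For $\lambda>0$, apply Proposition~\ref{p:imm} to $W(A|\xi):=f_0(A)+\lambda|A|^2$ on $\{\det>0\}$. By continuity, $\Q W_0\le f_0+\lambda|\cdot|^2$ everywhere. The resulting immersions converge to $u$ weakly in $W^{1,2}$. Hence $\|\nabla y_j\|_{L^2}^2-\|\nabla u\|_{L^2}^2=\|\nabla y_j-\nabla u\|^2_{L^2}+o(1)$, and
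\[
\limsup_{j\to\infty}\int_\Sigma\big(f_0(\nabla y_j)+\lambda|\nabla y_j-\nabla u|^2\big)\,dx\le\int_\Sigma f_0(\nabla u)\,dx .
\]
Take a diagonal sequence as $\lambda\to\infty$. The opposite inequality for the energies follows from Fatou's lemma.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The lower bound is Proposition~\ref{p:liminf}. For the upper bound, let $y,b\in C^\infty(\overline\Sigma,\R^3)$ satisfy $(\nabla y|b)\in\mathcal D$ on $\overline\Sigma$. By Proposition~\ref{p:imm} and a diagonal argument, it is enough to find smooth $u_\rho\to y$ with $\mathcal I_\rho(u_\rho)\to\int_\Sigma W(\nabla y|b)\,dx$.

Write $x'=(x_1,x_2)$ and set
\[
P(x',s):=\det\big(\nabla y(x')+s\nabla b(x')\,\big|\,b(x')\big),
\]
so that $P(x',0)>0$. By the implicit function theorem there is a smooth function $\zeta(x',t)$, defined for $x'\in\overline\Sigma$ and small $|t|$, such that
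\[
\zeta(x',0)=0,\qquad\int_0^{\zeta(x',t)}P(x',s)\,ds=t\,P(x',0).
\]
Let $Y(x',t):=y(x')+\zeta(x',t)b(x')$. Then
\[
\nabla Y=\big(\nabla y+\zeta\nabla b+b\otimes\nabla_\alpha\zeta\,\big|\,\partial_t\zeta\,b\big),\qquad\det\nabla Y=P(x',\zeta)\,\partial_t\zeta=P(x',0).
\]
Moreover $\nabla Y(x',0)=(\nabla y|b)$. So, for small $|t|$, the gradient $\nabla Y$ takes values in a compact subset of $\mathcal D$. The maps $u_\rho(x):=Y(x',\rho x_3)$ converge uniformly to $y$, and by ($H_1$)
\[
\mathcal I_\rho(u_\rho)=\int_{\Sigma_1}W(\nabla Y(x',\rho x_3))\,dx\to\int_\Sigma W(\nabla y|b)\,dx' .\qedhere
\]
\end{proof}

For Mooney--Rivlin films the limit is explicit. The computation is in the Appendix.

\begin{cor}\label{c:MR}
Let $W$ be given by \eqref{MR}. Then $\mathcal I_\rho$ $\Gamma$-converges to $\mathcal I_0$, with
\begin{equation}\label{pipkin}
\Q W_0(A)=a_1(\mu_1^2+\mu_2^2+\mu_3^2)+a_2(\mu_1^{-2}+\mu_2^{-2}+\mu_3^{-2}).
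\end{equation}
Here $\lambda_1\ge\lambda_2$ are the singular values of $A$, and
\[
\mu_1:=\max\{\lambda_1,1\},\qquad\mu_2:=\max\{\lambda_2,\mu_1^{-1/2}\},\qquad\mu_3:=(\mu_1\mu_2)^{-1}.
\]
\end{cor}

Finally, we show that ($H_3$) cannot be replaced by coercivity with a smaller exponent. The mechanism is the cavitation studied by Ball and Murat~\cite{BM}.

\begin{prop}\label{p:sharp}
Let $1<p<2$ and $W(F):=|F|^p+|\cof F|^p+1/\det F$ on $\{\det F>0\}$. Define $\mathcal I_\rho$ as in \eqref{Irho}, with $W^{1,p}$ in place of $W^{1,2}$. Let $u(x):=\lambda(x_1,x_2,0)$. If $\lambda$ is large, there are $u_\rho\to u$ uniformly such that
\[
\limsup_{\rho\to0}\mathcal I_\rho(u_\rho)<\int_\Sigma\Q W_0(\nabla_\alpha u)\,dx .
\]
\end{prop}

\begin{proof}
We have $|\cof(A|\xi)|\ge J(A)$, and $J^p$ is polyconvex. Hence $\Q W_0(\nabla_\alpha u)\ge\lambda^{2p}$.

For $\lambda>1$, the planar map $z(x'):=\sqrt{|x'|^2+\lambda^2-1}\,x'/|x'|$ belongs to $W^{1,p}(B_1,\R^2)$ and equals $\lambda x'$ on $\partial B_1$. It satisfies $\det\nabla z=1$ and $|\nabla z|\le2\lambda/|x'|$. Exhaust $\Sigma$, up to a null set, by disjoint discs $B_{r_i}(x_i)$ with $r_i\le\rho$. For $x'\in B_{r_i}(x_i)$ set
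\[
u_\rho(x):=\big(\lambda x_i+r_iz((x'-x_i)/r_i),\ \rho x_3\big).
\]
Then $u_\rho\in W^{1,p}(\Sigma_1,\R^3)$ and $u_\rho\to u$ uniformly. Since $p<2$, we have $\mathcal I_\rho(u_\rho)\le C_p\lambda^p|\Sigma|$, which is smaller than $\lambda^{2p}|\Sigma|$ for large $\lambda$.
\end{proof}

\section{Appendix}

We give here the proofs of Lemma~\ref{l:NK} and Corollary~\ref{c:MR}.

\begin{proof}[Proof of Lemma~\ref{l:NK}]
It is enough to approximate $w$ uniformly by smooth immersions whose metric is strictly smaller than $g$. We can then apply the Nash--Kuiper theorem, extend the resulting $C^1$ map, and mollify.

The set $\partial_2w(\DD)$ is negligible in $\R^3$. After adding $x_2b$ to $w$, for a suitable small vector $b$, we may therefore assume that $\partial_2w$ never vanishes. Since $\DD$ is contractible, the planes $(\partial_2w)^\perp$ admit a smooth orthonormal frame, by which we identify each of them with $\mathbb C$. Let $z(x)\in\mathbb C$ be the component of $\partial_1w(x)$ in that plane. For $\delta>0$ put
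\[
R:=\sqrt{|z|^2+\delta^2},\qquad\gamma(x,s):=R\,\frac{Re^{is}+z}{R+\bar ze^{is}} .
\]
Then $|\gamma|=R$. By the mean value property of holomorphic functions, the average of $\gamma(x,\cdot)$ over a period is $z(x)$. Thus $\Gamma(x,s):=\int_0^s(\gamma(x,\tau)-z(x))\,d\tau$ is periodic in $s$. We regard $\Gamma$ as a map into $\R^3$ and set $w_N(x):=w(x)+\Gamma(x,Nx_1)/N$.

As $N\to\infty$ we have, uniformly on $\DD$,
\[
w_N\to w,\qquad\partial_2w_N\to\partial_2w,\qquad\partial_1w_N=(\partial_1w-z)+\gamma(x,Nx_1)+O(1/N).
\]
Hence $\nabla w_N^T\nabla w_N\to\nabla w^T\nabla w+\delta^2e_1\otimes e_1$ uniformly. This limit is positive definite because $\partial_2w\ne0$, and it is strictly smaller than $g$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:MR}]
Only \eqref{pipkin} needs a proof. For $\nu_1,\nu_2>0$ put $\nu_3:=(\nu_1\nu_2)^{-1}$ and
\[
h_\pm(\nu_1,\nu_2):=\nu_1^{\pm2}+\nu_2^{\pm2}+\nu_3^{\pm2}.
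\]
A tangential component of $\xi$ increases both terms of $W(A|\xi)$. Hence $W_0(A)=(a_1h_++a_2h_-)(\lambda_1,\lambda_2)$ when $A$ has rank two. Let $H_\pm(A):=h_\pm(\mu_1,\mu_2)$. Since $\mu_i\ge\lambda_i$, Lemma~\ref{l:inv}(i) gives $\Q W_0\le a_1H_++a_2H_-$.

The functions $h_\pm$ are convex in $(\log\nu_1,\log\nu_2)$, with partial derivatives $\pm2(\nu_i^{\pm2}-\nu_3^{\pm2})$. At $(\mu_1,\mu_2)$ these derivatives are nonnegative, and the $i$-th one vanishes if $\mu_i>\lambda_i$. Thus $(\mu_1,\mu_2)$ minimizes both $h_+$ and $h_-$ on $\{\nu_1\ge\lambda_1,\ \nu_2\ge\lambda_2\}$. In particular $a_1H_++a_2H_-\le W_0$. It remains to show that $H_+$ and $H_-$ are polyconvex.

By the monotonicity of eigenvalues,
\[
H_+(A)=\min\{\tr C+1/\det C:\ C>0,\ C\ge A^TA\}.
\]
The function being minimized is convex, and so is the set $\{(A,C):C\ge A^TA\}$. Hence $H_+$ is convex, as observed in~\cite{Pip2}.

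Next, $H_-(A)=k(\|A\|,J(A))$, where for $s,j\ge0$
\[
k(s,j):=\begin{cases}
3&\text{if }s\le1,\ j\le1,\\
s^{-2}+2s&\text{if }s\ge1,\ j\le\sqrt s,\\
2j^{-1}+j^2&\text{if }j\ge1,\ s\le\sqrt j,\\
s^{-2}+s^2j^{-2}+j^2&\text{if }s\ge1,\ \sqrt s\le j\le s^2 .
\end{cases}
\]
This function is $C^1$ and nondecreasing in each variable. Its Hessian is clearly positive semidefinite in the first three regions. In the fourth, $k_{ss}$ and $k_{jj}$ are positive and
\[
k_{ss}k_{jj}\ge2j^{-2}(6s^2j^{-4}+2)\ge16s^2j^{-6}=k_{sj}^2,
\]
because $j^4\ge s^2$. So $k$ is convex. Since $\|A\|$ is convex in $A$ and $J(A)$ is convex in the minors of $A$, the function $H_-$ is polyconvex.
\end{proof}

\end{document}
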